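\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\pa}{\partial}\newcommand{\e}{\epsilon}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\cZ}{\mathcal Z}\newcommand{\cR}{\mathcal R}\newcommand{\cN}{\mathcal N}
\newcommand{\sw}{\mathsf w}
\title{Infinite cascades from small data\\ in three dispersive fluid equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study transfer to high frequencies over infinite time for periodic gravity water waves with vorticity, the $\beta$-plane equation and the dispersive SQG equation. For the first two we construct global smooth solutions that start arbitrarily close to equilibrium in any Sobolev norm, and whose vorticity grows in $H^\sigma$ like $t^\sigma$ for every $\sigma>0$. A fixed amount of enstrophy escapes to infinite frequency. For the third we prove that generic data, in open sets accumulating at the rest state, become unbounded in finite or infinite time. The global solutions are built from $t=+\infty$, by a monotone energy that treats separately a sheared vortical layer and the undamped waves around it.
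\end{abstract}

\tableofcontents

\section{Introduction}

Can a small smooth solution of a dispersive equation on a torus keep moving to higher frequencies forever? Bourgain \cite{Bo} phrased this as the existence of orbits that are unbounded in Sobolev spaces. Maspero and Murgante \cite{MM} began the study of such transfers for quasilinear dispersive equations, and named three fluid models as the goal: gravity water waves, the $\beta$-plane equation and the dispersive surface quasi-geostrophic (SQG) equation. For a model problem they obtained growth from size $\delta$ to size $K$ in finite time. Langella, Maspero, Murgante and Terracina \cite{LMMT} obtained the same for water waves with constant vorticity. In both works the solution is lost after the time of growth.

In this paper we prove unbounded growth along a single solution for each of the three models. The first is the free boundary Euler system in $\mathcal D_\eta=\{x\in\T,\ y<\eta(t,x)\}$, $\T=\R/2\pi\Z$:
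\begin{equation}\label{WW}
\pa_tu+u\cdot\nabla u+\nabla P=-ge_2,\quad \operatorname{div}u=0,\qquad
\eta_t=u_2-u_1\eta_x,\quad P=0\ \text{ at } y=\eta ,
\end{equation}
with $u_2\to0$ as $y\to-\infty$. It has the equilibria $\eta=0$, $u=Sye_1$, of constant vorticity $-S$. The other two models are posed on $\T^2$, for functions of zero mean, with $\nabla^\perp=(-\pa_y,\pa_x)$:
\begin{align}
\pa_t\omega+u\cdot\nabla\omega+\beta u_2&=0,& u&=\nabla^\perp\Delta^{-1}\omega,\label{BP}\\
\pa_t\theta+u\cdot\nabla\theta+\beta u_2&=0,& u&=-\nabla^\perp|D|^{-1}\theta.\label{SQG}
\end{align}

\begin{theorem}[Water waves]\label{thm:ww}
Let $g>0$, $S\neq0$, $s\ge0$ and $\delta>0$. There is a smooth solution of \eqref{WW}, defined for all $t\ge0$, with
\[
\|\eta(0)\|_{H^s}+\|u(0)-Sye_1\|_{H^s(\mathcal D_{\eta(0)})}\le\delta ,
\]
and with the following properties. The function $a=\operatorname{curl}u+S$ is supported in $-4\le y\le-2$, and
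\[
\lim_{t\to\infty}t^{-\sigma}\|a(t)\|_{H^\sigma}\in(0,\infty)\qquad\text{for every }\sigma>0 .
\]
Moreover $a(t)\rightharpoonup0$ in $L^2$, although $\|a(t)\|_{L^2}$ is constant. Every Sobolev norm of $\eta(t)$ decays faster than any power of $t$.
\end{theorem}

\begin{theorem}[$\beta$-plane]\label{thm:bp}
Let $\beta\ne0$, $s\ge0$ and $\delta>0$. There is a smooth solution of \eqref{BP}, defined for all $t\ge 0$, with $\|\omega(0)\|_{H^s}\le\delta$ and $\sup_t\|\omega(t)\|_{L^\infty}\le\delta$, such that
\[
\lim_{t\to\infty}t^{-\sigma}\|\omega(t)\|_{H^\sigma}\in(0,\infty)\quad\text{for every }\sigma>0,
\qquad
\lim_{N\to\infty}\lim_{t\to\infty}\sum_{|p|>N}|\hat\omega(t,p)|^2>0 .
\]
\end{theorem}

\begin{theorem}[Dispersive SQG]\label{thm:sqg}
Let $\beta\neq0$, $s>2$, and let $\e>0$ be small. Let $\mathcal O$ be the set of $\theta_0\in H^s(\T^2)$ that are odd in $y$ and satisfy $\|\theta_0-\e\sin y\|_{H^s}<\e^2$. For $\theta_0$ in a dense $G_\delta$ subset of $\mathcal O$, the solution of \eqref{SQG} is unbounded in $H^s$ on its maximal forward interval of existence.
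\end{theorem}

In Theorems \ref{thm:ww} and \ref{thm:bp} the solutions are global, every norm above the conserved one tends to infinity at an exact rate, and the orbits are not precompact in $L^2$. The proofs give a solution for every small multiple of a Gevrey asymptotic profile, with a short enough period in $x$ in the case of \eqref{BP}.

The results have limits. In Theorem \ref{thm:ww} the cascade takes place in the bulk of the fluid and the surface flattens, so nothing is proved about irrotational waves or unbounded growth of the surface. Theorems \ref{thm:ww} and \ref{thm:bp} concern special data, and the enstrophy that escapes is a small part of the total. Theorem \ref{thm:sqg} does not decide between blow-up and growth in infinite time. The fate of the solutions in \cite{MM,LMMT} remains open.

As in \cite{MM}, the growth is driven by a transport operator with absolutely continuous spectrum. Here it is a shear, which turns a profile $f_\infty$ into the layer $f_\infty(x-ty,y)$. Two facts make it hard to follow this layer forever. First, its vorticity does not decay, so its short wave instabilities do not weaken with time. Second, it is coupled to surface waves or Rossby waves that are not damped. For \eqref{BP} there is a third difficulty. Small data force the gradient of potential vorticity to be close to $\beta$ everywhere, so vorticity is created at all latitudes, including the critical points that every periodic shear has.

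\smallskip
\noindent{\bf Related literature.}
For semilinear equations, finite growth goes back to \cite{CKSTT}. Unbounded orbits are known for the Szeg\H o equation \cite{GG}, for NLS on $\R\times\T^2$ \cite{HPTV} and, recently, for NLS on $\T^2$ \cite{Ch}. Finite growth for quasilinear NLS is proved in \cite{CGIS}.

The closest work to Theorems \ref{thm:ww} and \ref{thm:bp} is nonlinear inviscid damping for the Euler equation near monotone shears \cite{BM,IJ,MZ,HIZ}. There the domain has no free surface, and $\beta=0$. For the linearized $\beta$-plane equation see \cite{WZZ}. We take from \cite{BM} the use of time dependent Gevrey multipliers to control echoes; the role of high regularity is shown in \cite{DM}. Solving from $t=+\infty$ is the approach of Caglioti and Maffei \cite{CM} to Landau damping. We also use a ghost weight in the manner of Alinhac \cite{Al} and a cut-off construction of Ingham \cite{In}.

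Theorem \ref{thm:sqg} is more elementary. It adapts the twisting argument of \cite{DEJ}, Koch's perturbation \cite{Ko} and Hani's use of Baire's theorem \cite{Ha}. Alazard and Said \cite{AS} combined the last two to prove generic growth for the Euler equation.

\subsection{Scheme of the proof}

\noindent{\bf Step 1: two weights.} The layer is measured by a multiplier $A$ adapted to the shear, and the waves by a stronger multiplier $B$. Both have Gevrey size at moderate frequencies and polynomial size at very high ones (Section \ref{sec:fs}).

\smallskip\noindent{\bf Step 2: resonances.} The weight $A$ contains a factor of order $-3/2$ in the physical frequency. Together with a cancellation in the Euler nonlinearity, this factor makes all echo interactions smaller than the time derivative of the weight (Section \ref{sec:res}).

\smallskip\noindent{\bf Step 3: the effective systems.} For \eqref{WW} we couple the layer to the surface equations (Section \ref{sec:ww}). For \eqref{BP} we split the Biot--Savart law into a part that preserves the support of the layer and a part that feeds the waves (Section \ref{sec:bp}). In both cases the total energy is nondecreasing while it is small.

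\smallskip\noindent{\bf Step 4: growth.} We prescribe the layer at time $T$, solve backward and let $T\to\infty$. Section \ref{sec:sqg}, on \eqref{SQG}, is independent of the rest.

\section{Functional setting}\label{sec:fs}

We write $\la z\ra=\max(1,|z|)$ and $\{\phi,a\}=\nabla^\perp\phi\cdot\nabla a$. The Fourier coefficients of $a$ in $x$ are $a_k(y)$, and $p=(k,\zeta)$ is dual to $(x,y)$. The norm $\|\cdot\|$ is that of $L^2$, on $\T\times\R$ or on $\T^2$. We fix
\[
\nu=\tfrac1{30},\qquad \gamma=1-\nu,\qquad \ell=t^{3\nu}=t^{1/10},\qquad n=\frac{2400\,t}{\log t},
\]
and always assume $t\ge T_0$ with $T_0$ large. Constants do not depend on $t$.

\smallskip\noindent{\bf Gevrey functions.} Gevrey means of index $1.01$. A periodic Gevrey function $X(y)$ satisfies $|\hat X(\xi)|\le Ce^{-3|\xi|^\gamma}$. We fix a Gevrey cut-off $\chi(y)$, equal to $1$ on $[-1,1]$ and supported in $[-\frac32,\frac32]$. By the Paley--Wiener theorem,
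\begin{equation}\label{PW}
|\widehat{e^{\tau y}\chi}(\xi)|\le Ce^{\frac32|\tau|-3|\xi|^\gamma},\qquad\tau\in\R .
\end{equation}
A {\em profile} is a real Gevrey function $f_\infty\neq0$ on $\T\times\R$, supported in $|y|\le\frac12$, with zero average in $x$.

Let $\cZ$ be the set of real smooth functions on $\T\times\R$ with zero integral and support in $|y|\le1$. For $a\in\cZ$ we define $\nabla\Delta^{-1}a$ by the Fourier transform on $\T\times\R$. Its zero mode is $(0,\int_{-\infty}^ya_0)$, which is supported in $|y|\le1$.

\smallskip\noindent{\bf The weights.} For $r\ge0$ set
\[
W(r)=W(t,r)=\Big(2-\frac1{\log t}\Big)\,n\log\Big(1+\frac{r^\gamma}{n}\Big),\qquad W'=\pa_rW .
\]

\begin{lemma}\label{lem:W}
\begin{itemize}
\item[(i)] $W$ is increasing and concave in $r$. One has $W\le2r^\gamma$, $W'\le2r^{-\nu}$, $rW'\le\min(W,2n)$ and $|W''|\le W'/r$. For $r\geq 4$ one has $rW'\ge1$.
\item[(ii)] Let $\varsigma=2^\gamma-1<1$. Then $W(r_1+r_2)\le W(r_1)+\varsigma W(r_2)$ for $r_2\le r_1$. For all $c,N>0$, one has $e^{-cW(r)}\le C_{c,N}\la r\ra^{-N}$ when $t\ge T_{c,N}$.
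\item[(iii)] $\pa_tW\ge W/(2t\log^2t)$, and $\pa_tW\ge10\min(1,r/(t\ell))$ for $r\ge1$.
\end{itemize}
\end{lemma}
\begin{proof}
Item (i) follows from the formula for $W'$. For (ii), concavity gives $W(r_1+r_2)-W(r_1)\le W(2r_2)-W(r_2)$. Also $W(2r)\le2^\gamma W(r)$, since $W$ is a concave function of $r^\gamma$ vanishing at $0$. The last claim of (ii) holds because $n\log(1+r^\gamma/n)$ increases with $n$, and $n\to\infty$.

For (iii), differentiation gives
\[
\pa_tW\ge\frac W{2t\log^2t}+\frac{1200}{\log t}\Big(\log(1+X)-\frac X{1+X}\Big),\qquad X=\frac{r^\gamma}n ,
\]
and the bracket is nonnegative. If $r\ge t^{1+2\nu}$, then $X\ge t^{\nu/2}$ and the bracket is at least $\frac\nu4\log t$, so $\pa_tW\ge10$. If $1\le r\le t^{1+2\nu}$, then $W\ge\frac12\min(r^\gamma,n)\ge rt^{-2\nu}/(2\log t)$, and the first term suffices.
\end{proof}

Define the even functions
\[
r(p)=\max(|k|,|\zeta+kt|),\qquad \rho(p)=\la k\ra t+(t^{2\nu}+\zeta^2)^{1/2},\qquad \Lambda(p)=(\ell^2+|p|^2)^{1/2}.
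\]
The first two are subadditive, and $r\le\rho$. If $k\ne0$, then $t\le|p|+r\le2|p|r$. Let $\vartheta$ be smooth, with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
\[
m=(t/\Lambda)^{3/2},\qquad \mu=\exp\big(-\vartheta(r/t^{6/5})\arctan(\zeta/k)\big),\qquad \kappa=\min\Big(1,\frac{\la r\ra}{t\ell}\Big),
\]
with $\mu=1$ for $k=0$. The two multipliers are
\begin{equation}\label{AB}
A=e^{W(r)}\,m\,\mu,\qquad B=t^2\ell^{-3}\rho^{-1/2}e^{W(\rho)} .
\end{equation}
For each $t$ they grow polynomially in $p$, so all computations below are justified for smooth functions. For $a\in\cZ$ we set
\[
D=\|\sqrt\kappa Aa\|^2,\qquad R_k=\|\la\zeta/k\ra^{-1}A\hat a(k,\cdot)\|_{L^2_\zeta},\qquad R^2=\sum_{k\ne0}R_k^2 .
\]

\begin{lemma}\label{lem:basic}
Let $a\in\cZ$.
\begin{itemize}
\item[(i)] $R^2\le C\ell D$ and $\|\xi^{-1}A\hat a(0,\xi)\|_{L^2_\xi}\le C\|Aa\|$.
\item[(ii)] Let $f$ and $\mathsf f$ denote $a$ and $\Delta^{-1}a$ written in the coordinates $(x-ty,y)$. For all $s,N$ and $t\ge T_{s,N}$,
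\[
\|f\|_{H^s}+t^{4/3}\|\nabla\mathsf f\|_{H^s}\le C_s\|Aa\|,\qquad \|X\|_{H^s}\le C_{s,N}t^{-N}\|BX\|\quad\text{for every }X .
\]
\item[(iii)] If $a=f_\infty(x-ty,y)$ for a profile $f_\infty$, then $\|Aa\|\le C(f_\infty)$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) If $|\zeta|\le|k|t/2$, then $r\ge t/2$ and $\ell\kappa\ge\frac12$. Otherwise $\la\zeta/k\ra^{-2}\le4t^{-2}\le4\ell\kappa$. Next, $A(0,\xi)\ge c(t/\ell)^{3/2}$ for all $\xi$, and the reverse inequality holds for $|\xi|\le1$. The support and the zero integral give $|\hat a(0,\xi)|\le C|\xi|\|a_0\|_{L^2}$. This proves the second bound.

(ii) We have $1/m\le C\la r\ra^{3/2}$. On $k\ne0$ we have $|p|^{-2}\le4r^2t^{-2}$. On $k=0$ we have $1/m\le C(\ell\la r\ra/t)^{3/2}$, and $(\ell/t)^{3/2}\le t^{-4/3}$. Now use (i), Lemma \ref{lem:W}(ii) and $\rho\ge\max(t,|p|)$.

(iii) For $k\ne0$ we have $A\le Cr^{3/2}e^{2r^\gamma}$.
\end{proof}

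\begin{lemma}\label{lem:growth}
Let $f(t)$ be supported in $|y|\le1$ and converge to a profile $f_\infty$ in every $H^s$. On $\T\times\R$ or on $\T^2$, the function $a=f(t,x-ty,y)$ tends weakly to $0$, and
\[
t^{-\sigma}\|a(t)\|_{H^\sigma}\longrightarrow\||\pa_x|^\sigma f_\infty\|\qquad\text{for all }\sigma\ge0 .
\]
\end{lemma}
\begin{proof}
We have $\hat a(k,\zeta)=\hat f(k,\zeta+kt)$ and $|t^{-1}\la p\ra-|k||\le C\la r\ra/t$. Apply Parseval's identity. On $\T^2$ it holds on each shifted lattice $\Z+kt$, because the support lies in one period.
\end{proof}

\section{Analysis of resonances}\label{sec:res}

This section contains the estimate for the layer. The functions $\Psi$ and $b'$ represent the waves.

\begin{proposition}\label{prop:inner}
Let $a(t),a'(t)\in\cZ$ with $\|Aa'\|\le C\|Aa\|$. Let $\Psi,b'$ be real functions on $\T\times\R$, and assume
\[
a_t+ya_x+\beta\pa_x\Delta^{-1}a+\{\Delta^{-1}a+\Psi,a\}+\{\Delta^{-1}a',b'\}=F .
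\]
Set $Y=\|B\la p\ra^2\Psi\|+\|Bb'\|$. Then
\begin{equation}\label{inner}
\frac12\frac d{dt}\|Aa\|^2\ge5D+\frac12R^2+\la AF,Aa\ra-C\|Aa\|\Big(D+\frac{Y^2}\ell\Big).
\end{equation}
\end{proposition}

\begin{proof}
{\em Linear terms.} The term with $\beta$ is a skew-adjoint multiplier. The transport acts on $\hat a$ as $D_t=\pa_t-k\pa_\zeta$, and $D_tr=0$. We compute
\[
D_t\log m=\frac{3}{2t\Lambda^2}\big((1-3\nu)\ell^2+k^2+\zeta(\zeta+kt)\big).
\]
For $k=0$ this is at least $1/t$. It can be negative only if $|\zeta+kt|\le|k|t$, and its negative part is at most $3|\zeta+kt|/(2t\Lambda)$.

If $|\zeta+kt|\le|k|t/2$, then $\Lambda\ge|k|t/2$, and this bound is at most $3\min(r/t^2,1/t)$. Otherwise $r\ge|k|t/2$, and the negative part is at most $\frac32\min(1,|k|/\ell)$. In both cases it is at most $3\kappa$.

Next, $D_t\log\mu=\vartheta k^2/|p|^2+O(1/t)$. The error is present only where $r\ge t^{6/5}$, and there $\kappa=1$. By Lemma \ref{lem:W}(iii), or by $D_t\log m\ge1/t$ when $r<1$,
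\[
D_t\log A\ge6\kappa+\vartheta k^2/|p|^2\ge5\kappa+\tfrac12\la\zeta/k\ra^{-2}\mathbf 1_{k\ne0}.
\]
This gives the first two terms of \eqref{inner}.

\smallskip
{\em Conventions for the brackets.} In each convolution let $q=(l,\xi)$ be the input frequency with the smaller value of $r$, and split ties equally. Let $p'=(k',\zeta')$ be the other input, let $p=p'+q$, and put $r'=r(p')$. We write $X\preceq X'$ for $X\le C\la r(q)\ra^CX'$.

By Lemma \ref{lem:W}(ii), the exponential weights leave a spare factor $e^{-(1-\varsigma)W(r(q))}$. It absorbs all powers of $\la r(q)\ra$ and allows the use of Young's inequality. The factor $\mu$ is bounded above and below, and $\kappa(p')\preceq\kappa(p)$. We also have
\begin{equation}\label{cross}
|q\times p'|\le2r(q)r',\qquad|q\times p'|\le|q|\min(|p|,|p'|),\qquad q\times p'\ne0\ \Rightarrow\ |p'|\ge1 .
\end{equation}
If $l\ne0$, then $t\preceq|q|\preceq t$ and $1/m(q)\preceq1$. If $l=0$, then $|q|=r(q)$ and $1/m(q)\preceq(\ell/t)^{3/2}$. In that case one factor $1/|\xi|$ on $\hat a(q)$ or $\hat a'(q)$ is harmless, by Lemma \ref{lem:basic}(i).

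\smallskip
{\em The commutator.} For real $\phi$, the quantity $\la A\{\phi,a\},Aa\ra$ is a multiple of the real part of
\[
\int(p_1\times p_2)\,\hat\phi(p_1)\,\hat a(p_2)\,A(p)^2\,\overline{\hat a(p)},\qquad p=p_1+p_2 .
\]
Let $\cR$ be the region where
\[
\min(r(p_2),r(p))\ge\max(t^{4/3},4r(p_1)),\qquad\min(|p_2|,|p|)\ge4|p_1| .
\]
It is invariant under $(p_1,p_2,p)\mapsto(-p_1,p,p_2)$. By this symmetry we may replace $A(p)^2$ by $A(p)(A(p)-A(p_2))$ on $\cR$. There $p_1=q$, $p_2=p'$ and $\mu=\kappa=1$ at $p$ and $p'$. From $rW'\le2n$ and \eqref{cross} we get
\begin{equation}\label{comm}
|q\times p'|\,\Big|\frac{A(p)}{A(p')}-1\Big|\le Ce^{\varsigma W(r(q))}\big(n\,r(q)^2+|q|^2\big)\quad\text{on }\cR .
\end{equation}
Off $\cR$, either $r'\preceq t^{4/3}$ or $|p'|\le5|q|$.

\smallskip
{\em The term $\{\Delta^{-1}a,a\}$.} After symmetrization, the multiplier is
\[
K=|q\times p'|\,\Big|\frac1{|q|^2}-\frac1{|p'|^2}\Big|\,\frac{m(p)}{m(p')m(q)} .
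\]
Let $K_T$ and $K_R$ be its parts with $|q|^{-2}$ and $|p'|^{-2}$. We claim $K\preceq\kappa(p')$, which bounds this term by $C\|Aa\|D$.

On $\cR$, \eqref{comm} replaces $K_T$ by $(n\,r(q)^2+|q|^2)/(|q|^2m(q))$, which is $\preceq1$ both for $l=0$ and for $l\neq0$. The remaining cases are as follows.
\begin{itemize}
\item $l=0$. Then $m(p)\preceq m(p')$ and $K_R\preceq(\ell/t)^{3/2}\le1/(t\ell)$. Off $\cR$ we have $|k'|\preceq\min(r',t^{4/3})$, so $|\xi|K_T\preceq|k'|(\ell/t)^{3/2}\preceq\kappa(p')$.
\item $l\ne0$ and $|p'|\le|q|/2$. Then $|p|\ge|q|/2$, so $K\preceq|q\times p'||p'|^{-2}(\Lambda(p')/t)^{3/2}$. By \eqref{cross}, $K\preceq r'(\ell/t)^{3/2}$, and also $K\preceq t^{-1/2}(\ell^{3/2}+|p'|^{1/2})\preceq1$.
\item $l\ne0$ and $|p|\le|q|/2$. Here we use the cancellation $\big||q|^{-2}-|p'|^{-2}\big|\le C|p|/|q|^3$. It gives $K\preceq|q\times p'|\,t^{-3/2}\Lambda(p)^{-1/2}\preceq\min(r't^{-3/2},1)$.
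\item $l\ne0$ and $|p|,|p'|\ge|q|/2$. Then $m(p)\le Cm(p')$ and $K_R\preceq\min(r'/t^2,1)$. Also $K_T\preceq\min(r'/t^2,|p'|/t)$, which off $\cR$ is $\preceq\min(r'/t^2,1)$.
\end{itemize}
This proves the claim.

\smallskip
{\em Terms where $\Psi$ or $b'$ has the frequency $q$.} The spare factor is now
\[
e^{\varsigma W(r(q))-W(\rho(q))}\le C_N\rho(q)^{-N},\qquad \rho(q)\ge\max(t,r(q)).
\]
All other factors are bounded by fixed powers of $t$ and $\la r(q)\ra$. For $\{\Psi,a\}$ this follows from \eqref{comm} on $\cR$ and from \eqref{cross} off $\cR$. For $\{\Delta^{-1}a',b'\}$ it follows from $|q\times p'||p'|^{-2}\le|q|$. Since $\|Aa\|^2\le t\ell D$, the contribution is at most
\[
Ct^{-2}Y\|Aa\|^2\le C\|Aa\|D^{1/2}Y\ell^{-1/2}.
\]

\smallskip
{\em Terms where $\Psi$ or $b'$ has the frequency $p'$.} Since $rW'\ge1$ for $r\ge4$, we gain the factor
\[
e^{W(r')-W(\rho(p'))}\le C\min(1,\la r'\ra/t)\preceq(\ell\kappa(p))^{1/2}.
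\]
Moreover $\rho(p')/t\preceq\min(\la p'\ra,\Lambda(p))$. The remaining multipliers for $\Psi$ and for $b'$ are
\[
K_\Psi=H\frac{|q\times p'|}{\la p'\ra^2},\qquad K_b=H\frac{|q\times p'|}{|q|^2},\qquad H=\frac{\ell^3(\rho(p')/t)^{1/2}}{m(q)\Lambda(p)^{3/2}} .
\]
By \eqref{cross}, $K_b\preceq\ell^3/(|q|m(q))$. For $l=0$ we have $K_\Psi\preceq\ell^3(\ell/t)^{3/2}$. For $l\ne0$ and $|p'|\le|q|/2$ we have $K_\Psi\preceq\ell^3t^{-1/2}$. For $l\ne0$ and $|p'|\ge|q|/2$ we have $K_\Psi\le4K_b\preceq\ell^3/t$.

Thus all multipliers are $\preceq\ell^3t^{-1/2}\le1/\ell$, up to the harmless factor $1/|\xi|$. The contribution is again at most $C\|Aa\|D^{1/2}Y\ell^{-1/2}$, and \eqref{inner} follows.
\end{proof}

\section{Water waves}\label{sec:ww}

By a rescaling of time, and a reflection if $S<0$, we may take $S=1$. After a Galilean change of frame the equilibrium is $u=ye_1$ with surface $y=3$. We write the surface as $y=3+\eta$.

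\subsection{The effective system}

Let the vorticity be $-1+a$ with $a\in\cZ$, and write
\[
u=ye_1+\nabla^\perp\Delta^{-1}a+\nabla\Phi^h,\qquad\nabla\Phi^h=\nabla^\perp\Psi ,
\]
where $\Phi^h$ is periodic and harmonic in the fluid, and $\nabla\Phi^h\to0$ at depth. For $y\ge1$ we have $\nabla^\perp\Delta^{-1}a=\nabla\Phi^a$, with
\[
\Phi^a=\sum_{k\ne0}c_ke^{ikx-|k|(y-3)},\qquad|c_k|=\frac1{2|k|}\Big|\int e^{-|k|(3-y)}a_k(y)\,dy\Big| .
\]
Let $\psi$ and $\psi^h$ be the traces on the surface of $\Phi^a+\Phi^h$ and of $\Phi^h$. With $G(\eta)$ the Dirichlet--Neumann operator, put
\[
\cN=G(\eta)\psi^h+(\Phi^a_y-\eta_x\Phi^a_x)|_{y=3+\eta}.
\]
Near the surface the vorticity is constant, so Bernoulli's law holds there. It reads $\Phi_t+y\Phi_x+\frac12|\nabla\Phi|^2+\phi+gy+P=\mathrm{const}(t)$, where $\Phi=\Phi^a+\Phi^h$ and $\nabla^\perp\phi=\nabla\Phi$. On the surface, $\pa_x(\phi|_{y=3+\eta})=\cN$. Hence \eqref{WW} becomes
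\begin{equation}\label{WWeff}
\begin{cases}
a_t+ya_x+\{\Delta^{-1}a+\Psi,a\}=0,\\
\eta_t+(3+\eta)\eta_x=\cN,\\
\psi_t+(3+\eta)\psi_x=-g\eta-\pa_x^{-1}\cN-\frac12\psi_x^2+\dfrac{(\cN+\eta_x\psi_x)^2}{2(1+\eta_x^2)} .
\end{cases}
\end{equation}
The last equation holds modulo constants, and we take $\eta$ and $\psi$ of zero mean.

Conversely, a solution of \eqref{WWeff} solves \eqref{WW}. Indeed, $u_t+u\cdot\nabla u$ is curl free by the first equation. It is the gradient of a periodic function near the surface, hence everywhere.

We measure the surface by
\[
\sw_k=t^{3/2}\ell^{-3}e^{W(\la k\ra t)+(\frac12-\frac1t)|k|},\qquad
e_k=\big(g|\eta_k|^2+\min(|k|,t^6)|\psi_k|^2\big)^{1/2},\qquad Z=\sum_{k\ne0}\sw_ke_k .
\]

\begin{lemma}\label{lem:surface}
Let the last two equations of \eqref{WWeff} be projected on a finite set $0<|k|\le J$, which contains the spectrum of $\eta$ and $\psi$. If $Z,R\le1$, then, uniformly in $J$,
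\[
\dot Z\ge\frac{10}\ell Z-C\ell^{-3/2}R,\qquad\|B\la p\ra^2\chi\Psi\|\le C(Z+R).
\]
\end{lemma}

\begin{proof}
{\em The source.} Insert $\chi$ in the integral defining $c_k$. Use \eqref{PW}, the inequality $W(|k|t)\le W(r)+2|\zeta|^\gamma$, and $1/m\le C(\ell|k|\la\zeta\ra/t)^{3/2}$. We get $|c_k|\le Ce^{-|k|-W(|k|t)}(\ell/t)^{3/2}R_k$. Therefore
\[
Z_c:=\sum_k\sw_ke^{|k|/4}|c_k|\le C\ell^{-3/2}R .
\]

{\em Products.} If $|k_1|$ is the largest of $|k_1|,\dots,|k_j|$, Lemma \ref{lem:W}(ii) gives
\begin{equation}\label{prod}
\sw_{k_1+\dots+k_j}\le\sw_{k_1}\prod_{i\ge2}(\la k_i\ra t)^{-10}\sw_{k_i}.
\end{equation}
In the variable $z=y-3-\eta$, the function $\Phi^h$ solves
\[
\Delta\Phi^h=\pa_x(\eta_x\Phi^h_z)+\pa_z(\eta_x\Phi^h_x-\eta_x^2\Phi^h_z),\qquad G(\eta)\psi^h=\big((1+\eta_x^2)\Phi^h_z-\eta_x\Phi^h_x\big)|_{z=0}.
\]
On each Fourier mode, the Dirichlet operator $\nabla\Delta^{-1}\operatorname{div}$ is a constant matrix plus a kernel bounded by $C|k|e^{-|k||z-z'|}$. So it is bounded in the supremum norm in $z$, uniformly in $k$. By iteration, the term of degree $j$ in $G(\eta)\psi^h$ has a symbol bounded by $C^j\prod\la k_i\ra$.

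Expand also $e^{-|k|\eta}$ in the traces of $\Phi^a$. The surface equations then become power series in $(\eta,\psi,c)$. A term of degree $j$ has a symbol bounded by $C^j$, times $\la k_i\ra$ for each factor $\eta$ or $\psi$, times $e^{|k_i|/8}$ for each factor $c$. Put $Z_1=\sum\sw_k|k|e_k$. By \eqref{prod}, the nonlinear terms contribute at most $Ct^{-6}(Z+Z_c)(Z_1+Z_c)$ to $|\dot Z|$. The terms linear in $c$ contribute at most $CZ_c$.

{\em The linear flow.} The system $\eta_t+3\eta_x=|D|\psi$, $\psi_t+3\psi_x=-g\eta-\pa_x^{-1}|D|\psi$ conserves $e_k$ for $|k|\le t^6$. For larger $k$ it gives $\dot e_k\ge-\sqrt g\,|k|t^{-3}e_k$. On the other hand, $\pa_t\log\sw_k\ge10/\ell+|k|/t^2$. The term $Z_1/t^2$ thus absorbs all losses of derivatives, and the first inequality follows.

{\em The field in the strip.} Below the surface $\Phi^h=\sum\alpha_ke^{ikx+|k|(y-3)}$, and Green's formula gives
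\[
4\pi|k|\alpha_k=\int e^{-ikx-|k|\eta}\big(G(\eta)\psi^h+(|k|-ik\eta_x)\psi^h\big)dx .
\]
The weights $\sw^0_k=t^{3/2}\ell^{-3}e^{W(\la k\ra t)}$ also satisfy \eqref{prod}. Expanding the exponential, we find $\sw^0_k|\alpha_k|\le Ce^{|k|/4}(Z+Z_c)$. Since $B(k,\zeta)\le C\sw_k^0e^{2|\zeta|^\gamma}$, the second inequality follows from \eqref{PW}.
\end{proof}

\subsection{Conclusion and proof of Theorem \ref{thm:ww}}\label{sec:concl}

Fix a profile $f_\infty$ and a small $\e>0$. For $T>T_0$, project the surface equations on $0<|k|\le T$ and solve backward from
\[
a(T)=\e f_\infty(x-Ty,y),\qquad\eta(T)=\psi(T)=0 .
\]
This is a transport equation of Euler type coupled to an ODE. It has a smooth local solution, which continues as long as $a$ is bounded in $H^3$ and supported in $|y|<1$, and $Z$ is small.

Put $E=\|Aa\|^2+Z^2$. Proposition \ref{prop:inner}, applied with $\chi\Psi$ and $\beta=b'=F=0$, together with Lemma \ref{lem:surface} and $R^2\le C\ell D$, gives
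\begin{equation}\label{mono}
\tfrac12\dot E\ge\big(1-C\ell^{-1/2}-C\sqrt E\big)\Big(D+\frac{Z^2}\ell\Big)\ge0
\end{equation}
as long as $E$ is small. By Lemma \ref{lem:basic}(iii), $E(t)\le E(T)\le C\e^2$. By Lemma \ref{lem:basic}(ii), the vertical velocity in the strip is $O(\e t^{-4/3})$, so the support stays in $|y|\le\frac34$. Hence the solution exists on $[T_0,T]$.

In the coordinates $(x-ty,y)$, Lemma \ref{lem:basic}(ii) gives $\|\pa_tf\|_{H^s}\le C_s\e t^{-4/3}$ for $t\ge T_s$. Therefore
\begin{equation}\label{conv}
\|f(t)-\e f_\infty\|_{H^s}\le C_s\e\,t^{-1/3},\qquad T_s\le t\le T .
\end{equation}
On $[T_0,T_s]$ the $H^3$ norm of $a$ is bounded, and $\chi\Psi$ is bounded in every Sobolev space. The usual tame estimate $|\frac d{dt}\|a\|_{H^s}|\le C_s\|a\|_{H^s}$ then gives $\|a(t)\|_{H^s}\le C_s\e$ on that interval. The functions $\eta$ and $\psi$ are $O(\e t^{-N})$ in an analytic norm.

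All these bounds are uniform in $T$. Along a sequence $T\to\infty$, the Arzel\`a--Ascoli theorem yields a smooth solution of \eqref{WWeff} on $[T_0,\infty)$ with the same bounds. Take $T_0$ as the initial time, choose $\e$ small in terms of $s$ and $\delta$, and apply Lemma \ref{lem:growth}. \qed

\section{The $\beta$-plane equation}\label{sec:bp}

Fix an odd Gevrey function $U$ on $\T$ with $U(y)=y$ on $[-1,1]$ and $|U'|\le1$. Assume for now that $|\beta|>\|U''\|_{L^\infty}$. Then $Q=\beta-U''=\pm V^2$, with $V>0$ Gevrey. For $\omega=-U'+w$, equation \eqref{BP} reads
\begin{equation}\label{pert}
w_t+Uw_x+Q\phi_x+\{\phi,w\}=0,\qquad\phi=\Delta_\T^{-1}w ,
\end{equation}
where $\Delta_\T$ is the Laplacian on $\T^2$. All functions in this section have period $2\pi/k_0$ in $x$. The large integer $k_0$ is chosen below.

\subsection{Splitting of the Biot--Savart law}

Put $y_t=\frac12+\frac1t$, and let $a\in\cZ$ be supported in $|y|\le y_t$. For $k\ne0$ and $\pm y\ge y_t$, the $k$-th mode of $\Delta^{-1}a$ equals $c^\pm_ke^{-|k|(|y|-y_t)}$. We extend these tails inward.

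Let $\Gamma$, $L$ and $\varpi$ be as in Lemma \ref{lem:gamma}, and let $k_0\ge2L$. Define
\[
\phi^{\rm ext}_k=c_k^+\Gamma(|k|(y-y_t))+c_k^-\Gamma(|k|(-y-y_t)),\qquad\phi_0^{\rm ext}=0,
\]
\[
\phi^{\rm in}=\Delta^{-1}a-\phi^{\rm ext},\qquad \mathcal Pa=\Delta\phi^{\rm ext}.
\]
Then $\nabla\phi^{\rm in}$ and $\mathcal Pa$ are supported in $|y|\le y_t$, so we may also regard them as functions on $\T^2$.

\begin{lemma}\label{lem:split}
With constants independent of $k_0$ and $\beta$,
\[
\|A\mathcal Pa\|\le CR,\qquad|\la A\phi^{\rm ext}_x,Aa\ra|\le\frac C{k_0}R^2,\qquad\|B\nabla\Delta_\T^{-1}\mathcal Pa\|\le C\ell^{-3/2}R .
\]
Moreover, on $|y|\le1$ one has $\nabla(\phi^{\rm in}+\Delta_\T^{-1}\mathcal Pa)=\nabla(\Delta^{-1}a+\phi^{\rm im})$, for a function $\phi^{\rm im}$ on $\T\times\R$ with $\|B\la p\ra^2\phi^{\rm im}\|\le CR$.
\end{lemma}

\begin{proof}
Let $\sigma=|\zeta/k|$ and $A_k=t^{3/2}(\ell+|k|)^{-3/2}e^{W(|k|t)}$. By \eqref{incr},
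\[
C^{-1}\la\sigma\ra^{-3/2}e^{-\varpi(\sigma)}A_k\le A(p)\le Ce^{\varpi(\sigma)}A_k,\qquad B(p)\le C\ell^{-3/2}|k|e^{\varpi(\sigma)}A_k .
\]
Since $c_k^\pm=-\frac1{2|k|}\int\Gamma(|k|(y_t\mp y))a_k\,dy$, Plancherel's formula and the Cauchy--Schwarz inequality give $A_k|c_k^\pm|\le C|k|^{-3/2}R_k$. Hence
\[
A|\hat\phi^{\rm ext}|\le C|k|^{-5/2}\la\sigma\ra^{-8}R_k,\qquad B|\hat\phi^{\rm ext}|\le C\ell^{-3/2}|k|^{-3/2}\la\sigma\ra^{-8}R_k .
\]
The three inequalities follow by integrating or summing in $\zeta$.

For $k\ne0$, the $k$-th mode of $\phi^{\rm in}+\Delta_\T^{-1}\mathcal Pa$ is the $2\pi$-periodization of that of $\Delta^{-1}a$. On $|y|\le1$, the nontrivial translates add up to
\[
d_k^+\Gamma(|k|(1+y))+d_k^-\Gamma(|k|(1-y)),\qquad|d_k^\pm|\le Ce^{-|k|}|c_k^\pm| .
\]
We take this as $\phi^{\rm im}_k$, and estimate it like $\phi^{\rm ext}_k$.
\end{proof}

\subsection{The effective system}

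We look for $w=a+b$, where $a$ is supported in $|y|\le y_t$, $b$ has zero mean on $\T^2$, and
\begin{equation}\label{BPeff}
\begin{cases}
a_t+ya_x+\beta\phi^{\rm in}_x+\{\phi^{\rm in}+\varphi,a\}+\{\phi^{\rm in},b\}=0,\\
b_t+Ub_x+Q\varphi_x+\{\varphi,b\}=0,\qquad\varphi=\Delta_\T^{-1}(b+\mathcal Pa).
\end{cases}
\end{equation}
The sum of these equations is \eqref{pert} with velocity $\nabla^\perp\phi^{\rm in}+\nabla^\perp\varphi$. This field has curl $a+b$. It differs from the Biot--Savart velocity only by its mean $\mathfrak m(t)e_1$, which a translation in $x$ removes.

\begin{lemma}\label{lem:outer}
Let $h=b/V$. Then $\|Bh\|$ and $\|Bb\|$ are equivalent, and
\[
\frac12\frac d{dt}\|Bh\|^2\ge\frac5\ell\|Bh\|^2-C\ell^{-3/2}R\|Bh\|-Ct^{-2}(R+\|Bh\|)\|Bh\|^2 .
\]
\end{lemma}

\begin{proof}
The equation for $h$ is
\[
h_t+Uh_x\pm V\pa_x\Delta_\T^{-1}Vh=\mp V\pa_x\Delta_\T^{-1}\mathcal Pa-\{\varphi,h\}-\frac{V'}V\varphi_xh .
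\]
Fix $k$ and set
\[
F(\zeta)=\log B,\qquad G^2=W'(\rho)-\frac1{2\rho},\qquad\mathsf s=\frac{\zeta}{(t^{2\nu}+\zeta^2)^{1/2}},\qquad w_k=W'(\la k\ra t)\le2t^{-\nu}.
\]
By Lemma \ref{lem:W}(i), $\frac12W'(\rho)\le G^2\le w_k$. Moreover
\[
F'=G^2\mathsf s,\qquad|F'|\le w_k\min(1,t^{-\nu}|\zeta|),\qquad|F''|\le Ct^{-\nu}w_k,\qquad|\pa_\zeta G|\le C\sqrt{w_k}/t ,
\]
and $|F(\zeta)-F(\zeta')|\le2|\zeta-\zeta'|^\gamma$. The last bound shows that Gevrey functions of $y$ are bounded multipliers for the norm $\|B\cdot\|$. The same holds for multiplication by $\chi$, as a map from $\T^2$ to $\T\times\R$.

{\em Linear terms.} For a Gevrey function $X$, the operator $\tilde X=BXB^{-1}$ has kernel $\hat X(\zeta-\zeta')e^{F(\zeta)-F(\zeta')}$. Taylor's formula and Schur's test give, in operator norm,
\[
\tilde U=U-iG\,U'\,\mathsf sG+O(t^{-\nu}w_k),\qquad
\|(\tilde V-V)\la D_y\ra^{-1}\|+\|\la D_y\ra^{-1}(\tilde V-V)\|\le Ct^{-\nu}w_k .
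\]
The operators $U\pa_x$ and $V\pa_x\Delta_\T^{-1}V$ are skew-adjoint, and $\pa_x\Delta_\T^{-1}\la D_y\ra$ is bounded. Since $|U'|\le1$ and $|\mathsf s|\le1$, the two linear terms contribute at most
\[
|k|\,\|GBh_k\|^2+Ct^{-\nu}\la k\ra w_k\|Bh_k\|^2
\]
in absolute value. On the other hand,
\[
\pa_t\log B\ge(\pa_tW)(\rho)+|k|G^2-C/t .
\]
The term $|k|G^2$ cancels the first contribution. The remaining errors are at most $\frac12(\pa_tW)(\rho)$, by Lemma \ref{lem:W}(iii) and $\la k\ra w_k\le W(\la k\ra t)/t$. What is left is at least $5/\ell$. The source is bounded by Lemma \ref{lem:split}.

{\em Nonlinear terms.} Lemma \ref{lem:split} gives $\|B\nabla\varphi\|\le C(R+\|Bh\|)$. By Lemma \ref{lem:W}(ii),
\[
B(p_1+p_2)\le C_N\rho(p_1)^{-N}B(p_1)B(p_2)\qquad\text{when }\rho(p_1)\le\rho(p_2).
\]
This bounds all terms except the part of $\{\varphi,h\}$ where $\min(\rho(p),\rho(p_2))\ge2\rho(p_1)$. Here $p_1$ is the frequency of $\varphi$, $p_2$ is that of $h$, and $p=p_1+p_2$. This region is symmetric, so we may subtract $B(p_2)$ from $B(p)$ as in Section \ref{sec:res}. Now
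\[
|p_2|\,|B(p)/B(p_2)-1|\le Cn\rho(p_1)e^{\varsigma W(\rho(p_1))},
\]
and the same argument applies.
\end{proof}

\subsection{Conclusion and proof of Theorem \ref{thm:bp}}

The first equation of \eqref{BPeff} has the form of Proposition \ref{prop:inner}, with
\[
F=\beta\phi_x^{\rm ext},\qquad\Psi=\phi^{\rm im}+\chi\Delta_\T^{-1}b,\qquad a'=a-\mathcal Pa,\qquad b'=\chi b .
\]
Thus $Y\le C(R+\|Bh\|)$. By Lemma \ref{lem:split} we can fix $k_0$ so that $|\la AF,Aa\ra|\le\frac12R^2$. Then $E=\|Aa\|^2+\|Bh\|^2$ satisfies \eqref{mono}, with $\|Bh\|$ in place of $Z$.

Fix a profile of period $2\pi/k_0$, and solve \eqref{BPeff} backward from $a(T)=\e f_\infty(x-Ty,y)$, $b(T)=0$. We first check solvability. The map $a\mapsto\phi^{\rm ext}$ is bounded from $H^j$ to $H^{j+2}$, because $|c_k^\pm|\le C|k|^{-3/2}\|a_k\|_{L^2}$. So for $(a,b)\in H^j\times H^{j+1}$, $j\ge3$, each equation is a transport equation whose velocity and source are as regular as its unknown. The usual iteration gives a smooth local solution, which continues while the $H^3\times H^4$ norm is bounded. We restart it at the dyadic times where $\Gamma$ changes.

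The iteration preserves the zero means. It also preserves the support condition, provided $\|\varphi_x\|_{L^\infty}<t^{-2}=|\dot y_t|$. Indeed, the sources in the equation for $a$ are supported in $|y|\le y_t$, and the vertical velocity outside that set is $\varphi_x$. By Lemma \ref{lem:basic}(ii), both continuation conditions follow from $E\le1$. Hence the solution exists on $[T_0,T]$, with $E\le C\e^2$.

As in Section \ref{sec:concl}, $f$ satisfies \eqref{conv}. The functions $b$ and $\varphi$ are $O(\e t^{-N})$ in $H^s$ for $t\ge T_{s,N}$, and $|\mathfrak m|\le C\e t^{-4/3}$. The tame estimate for \eqref{pert} gives $\|w\|_{H^s}\le C_s\e$ on $[T_0,T_s]$. Remove $\mathfrak m$ by the translation that vanishes at time $T$, and let $T\to\infty$ along a sequence. We obtain a smooth solution of \eqref{BP} on $[T_0,\infty)$ of the form
\[
\omega=-U'(y)+f(t,x-ty,y)+b(t),\qquad f(t)\to\e f_\infty,\quad b(t)\to0\quad\text{in every }H^s .
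\]
It satisfies $\|\omega(T_0)+U'\|_{H^s}\le C_s\e$ and $\sup_t\|\omega(t)+U'\|_{L^\infty}\le C\e$. By Lemma \ref{lem:growth}, $t^{-\sigma}\|\omega(t)\|_{H^\sigma}\to\e\||\pa_x|^\sigma f_\infty\|>0$ for $\sigma>0$. By the same lemma, the enstrophy that escapes to infinite frequency is $\e^2\|f_\infty\|^2$.

Finally, let $\beta\ne0$ be arbitrary. Choose $S>0$ so small that $|\beta|/S>\|U''\|_{L^\infty}$ and $S(\|U'\|_{H^s}+2)\le\delta$. Let $\omega$ be the solution above for the parameter $\beta/S$, with $\e$ small. Then $S\omega(T_0+St)$ solves \eqref{BP} and has all the stated properties. \qed

\section{The dispersive SQG equation}\label{sec:sqg}

We use the standard local theory of \eqref{SQG} in $H^s$, $s>2$. A solution continues while its $H^s$ norm is bounded, and it keeps any higher regularity. Oddness in $y$ is preserved.

\begin{lemma}\label{lem:twist}
If $\theta_0\in\mathcal O$ has a global solution, then its flow map satisfies $\|D\Phi_t\|_{L^\infty}\to\infty$.
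\end{lemma}
\begin{proof}
The quantities $\|\theta\|^2$ and $\||D|^{-1/2}\theta\|^2$ are conserved. All odd modes other than $\sin y$ have $|p|\ge\sqrt2$, so the difference of these quantities controls them. It follows that $\|\theta(t)-\e\sin y\|\le C\e^2$ for all $t$.

The function $\theta+\beta y$ is transported, hence so is the periodic function $H=\cos(y+\theta/\beta)$. Let $\bar H$ be its mean, and let $d(t,z)$ be the horizontal displacement of the particle $z$ in the lifted flow. Since $u_1$ has zero mean,
\[
\frac d{dt}\int d(t,z)\,(H(0,z)-\bar H)\,dz=\int u_1H=2\pi^2\e+O(\e^2).
\]
So the oscillation of $d(t,\cdot)$ grows at least linearly, and so does its gradient.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sqg}]
Let $\mathcal O_K$ be the set of data in $\mathcal O$ whose solution stays bounded by $K$ in $H^s$. These solutions are global. The set $\mathcal O_K$ is closed, by $L^2$ stability and weak lower semicontinuity of the norm. By Baire's theorem it suffices to show that it has empty interior.

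Suppose that $\mathcal O_K$ contains a ball of radius $\varrho$. We may take its centre $\theta_0$ smooth. Fix $M$ with $\varrho M^s>8K$. Since $\det D\Phi_t=1$, Lemma \ref{lem:twist} gives a time $T$, a unit vector $e$ and a small ball $\mathcal B\subset\{0<y<\pi\}$ with the following property: the phase $\varphi_t=e\cdot\Phi_t^{-1}$ satisfies $|\nabla\varphi_T|\ge M$ on $\Phi_T(\mathcal B)$.

Put $\Theta=\theta+\beta y$. Let $\mathsf A(0)\in C_c^\infty(\mathcal B)$ have unit $L^2$ norm, and solve
\[
\mathsf A_t+u\cdot\nabla\mathsf A=i\,\frac{\nabla^\perp\varphi_t\cdot\nabla\Theta}{|\nabla\varphi_t|}\,\mathsf A .
\]
Then $|\mathsf A|$ is transported. Let $w_N$ be the odd extension of $\operatorname{Re}(\mathsf Ae^{iN\varphi_t})$. By the usual expansion of a Fourier multiplier on an oscillating function, $w_N$ solves the linearization of \eqref{SQG} at $\theta$ on $[0,T]$, up to an error $O(1/N)$ in $L^2$. In addition, as $N\to\infty$,
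\[
\|w_N(T)\|\to1,\qquad N^{-s}\|w_N(0)\|_{H^s}\to1,\qquad\limsup N^s\|w_N(T)\|_{H^{-s}}\le M^{-s}.
\]

For large $N$ the datum $\theta_0+\frac\varrho4N^{-s}w_N(0)$ belongs to $\mathcal O_K$. Write its solution as $\theta+d_N$. Then $\|d_N\|_{H^s}\le2K$, and the $L^2$ estimate gives $\|d_N\|\le CN^{-s}$ on $[0,T]$. By interpolation, $\|\nabla d_N\|_{L^\infty}\to0$. So the term quadratic in $d_N$ is $o(N^{-s})$ in $L^2$, and therefore
\[
d_N=\tfrac\varrho4N^{-s}(w_N+o(1))\quad\text{in }L^2 .
\]
Pairing with $w_N(T)$, we obtain $\liminf\|d_N(T)\|_{H^s}\ge\frac\varrho4M^s>2K$. This is a contradiction.
\end{proof}

\appendix
\section{A cut-off adapted to the weight}

Define
\[
\varpi(\sigma)=4n\sigma/t\quad\text{for }\sigma\le t/2,\qquad\varpi(\sigma)=2n\log(2t+2\sigma)\quad\text{for }\sigma>t/2 .
\]
Let $k\ne0$ and $\sigma=|\zeta/k|$. Then $r\ge|k|\max(1,t-\sigma)$ and $\rho\le|k|(t+\sigma)+t^\nu$. The bounds $rW'\le2n$ and $W'\le2r^{-\nu}$ give
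\begin{equation}\label{incr}
W(|k|t)-W(r)\le\varpi(\sigma),\qquad W(\rho)-W(|k|t)\le\varpi(\sigma)+2 .
\end{equation}

\begin{lemma}\label{lem:gamma}
There are absolute constants $L,C$ with the following property. For each $t\ge T_0$ there is a real smooth function $\Gamma$ with $\Gamma(z)=e^{-z}$ for $z\ge0$, $\Gamma(z)=0$ for $z\le-L$, and
\[
|\hat\Gamma(\sigma)|\le C\la\sigma\ra^{-8}e^{-\varpi(|\sigma|)} .
\]
It can be chosen independent of $t$ on each dyadic interval.
\end{lemma}
\begin{proof}
Fix a dyadic interval of times. Let $\varpi_*(\sigma)$ be the supremum over it of $\varpi(\sigma)+8\log\la\sigma\ra$, and let $N_j=\lceil\varpi_*(2^{j+1})\rceil$. Since $n\log t=2400\,t$, the sum $\sum_{j\ge0}2^{-j}N_j$ is bounded by an absolute constant.

Let $h$ be the convolution, over all $j\ge0$, of $N_j$ copies of the uniform probability density on $[-2e\,2^{-j},0]$. Then $h$ is a smooth probability density, supported in $[-L,0]$ for an absolute $L$. If $2^j\le|\sigma|\le2^{j+1}$, each of the $N_j$ factors of level $j$ has Fourier transform at most $1/e$ in modulus. Hence $|\hat h(\sigma)|\le e^{-\varpi_*(|\sigma|)}$. For $|\sigma|\le1$ the function $\varpi$ is bounded.

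Take for $\Gamma$ the convolution of $h$ with $e^{-z}\mathbf 1_{z>0}$, divided by $\int h(z)e^zdz\ge e^{-L}$.
\end{proof}

\end{document}
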